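\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cl}{cl}

\title{Rational Points on Abelian Fibrations over Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Rational points are expected to be potentially dense on every variety of Kodaira dimension zero. For elliptic K3 surfaces this is a theorem of Bogomolov and Tschinkel. We prove potential density for every variety of Kodaira dimension at most zero that is fibered in abelian varieties over a curve, in any dimension and with no assumption on sections or singular fibers. In particular, it holds for every Calabi--Yau threefold that contains an abelian surface.
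\end{abstract}

\tableofcontents

\section{Introduction}

Rational points on a variety $X$ over a field $k$ are \emph{potentially dense} if $X(k')$ is Zariski dense for some finite extension $k'/k$. Over number fields, Campana's conjecture predicts this property for all varieties of Kodaira dimension zero (\cite[Theorem 5.1 and Conjecture 9.20]{Ca}). It is classical for abelian varieties. For simply connected varieties much less is known, and the basic result concerns surfaces with an elliptic fibration.

\begin{thm}[Bogomolov--Tschinkel, \cite{BT1,BT3}]\label{bt}
Rational points are potentially dense on every elliptic K3 surface and on every Enriques surface over a number field.
\end{thm}

The next case is that of Calabi--Yau threefolds fibered in abelian surfaces. It was taken up by Bogomolov, Halle, Pazuki and Tanimoto \cite{BHPT}. They prove potential density under additional hypotheses that provide a second fibration, and they apply this to threefolds constructed by Gross and Popescu. In higher dimension, Suzuki \cite{Su} constructs Calabi--Yau varieties with dense rational points, while Hassett--Tschinkel \cite{HT} and Gong \cite{Go} treat Lagrangian fibrations of hyper-K\"ahler varieties.

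The general mechanism is explained in \cite[Section 3]{HT}: one needs a multisection with dense rational points whose translates fill out the fibers. The difficulty is to find such a multisection when only one fibration is given. We show that over a curve the Kodaira dimension alone guarantees its existence. The main theorem is the following.

\begin{thm}\label{main}
Let $X$ be a smooth projective variety over a field $k$ of characteristic zero. Assume that $X_{\bar k}$ admits an abelian fibration over a curve and that $\kappa(X)\le 0$. Then rational points on $X$ are potentially dense. More precisely, over some finite extension $k'/k$ one of the following holds:
\begin{enumerate}
\item[\rm (1)] there is a dominant rational map from an abelian variety to $X$;
\item[\rm (2)] the images of the nonconstant $k'$-morphisms $\PP^1\to X$ are Zariski dense.
\end{enumerate}
\end{thm}

\begin{cor}
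Let $X$ be a smooth projective threefold over a number field with $K_X\cong\cO_X$ and $H^1(X,\cO_X)=0$. If $X_{\bar k}$ contains an abelian surface, then rational points on $X$ are potentially dense.
\end{cor}

Indeed, the surface has trivial normal bundle, so it moves in a base point free pencil. In Theorem \ref{main} the fibration may have multiple fibers, and its generic fiber need not be simple. The statement is birational, so it also applies to Calabi--Yau varieties with canonical singularities and to rationally connected varieties, whenever they carry a pencil of abelian varieties. In dimension two it recovers Theorem \ref{bt}. The hypothesis $\kappa(X)\le0$ cannot be omitted, even when the base is $\PP^1$ (\cite{CSS}).

We obtain the multisection by moving the branch points of a cover $\PP^1\to B$ of the base until a suitable $C^\infty$ section becomes holomorphic. This is a Noether--Lefschetz problem. The canonical bundle formula turns $\kappa(X)\le0$ into the statement that there are at least as many branch points as conditions. We then apply Green's density argument (\cite[Section 5]{CHM}), which Cox \cite{Cox} used to produce sections of elliptic surfaces. Its infinitesimal hypothesis is here a strong form of the ``salient ramification'' of \cite{BT2}. Most of the work goes into verifying this hypothesis, by an argument modeled on the Grauert--M\"ulich theorem (\cite[Chapter II, \S2]{OSS}).

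\section{Preliminaries}

We begin with the fibrations to be studied.

\begin{defn}
An \emph{abelian fibration over a curve} is a surjective morphism $f:X\to B$ from a smooth projective variety to a smooth projective curve whose generic fiber is a torsor under a nonzero abelian variety $A$.
\end{defn}

A multisection of degree $N$ defines a finite \'etale map $\nu$ from the generic fiber to $A$ with $\nu(x+a)=\nu(x)+Na$. For constant abelian varieties we use the following fact.

\begin{thm}[Frey--Jarden, \cite{FJ}]\label{fj}
A nonzero abelian variety over an algebraically closed field of characteristic zero has a point of infinite order. Hence it has a finitely generated Zariski dense subgroup.
\end{thm}

Now let $C$ be a smooth projective complex curve, and let $A$ be a polarized abelian scheme of relative dimension $g$ over a dense open subset $C^\circ$. We call the points of $C\setminus C^\circ$ \emph{punctures}. Let $\Lambda$ be the local system of period lattices and $\bar\Lambda$ its direct image on $C$. Put $\VV=\Lambda\otimes\CC$ and $\cV=\VV\otimes\cO$. The polarization $\langle\ ,\ \rangle$ identifies $\cV$ with its dual, and over $C^\circ$ there is an exact sequence
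$$0\to E\to\cV\to E^*\to0,$$
where $E$ is the bundle of invariant $1$-forms. The connection $\nabla$ induces the symmetric Higgs field $\theta:E\to K_C\otimes E^*$.

Let $\cV^{\ge0}\subset\cV^{>-1}$ be Deligne's extensions of $\cV$ to $C$, whose residues have eigenvalues in $[0,1)$ and $(-1,0]$ respectively. They are dual to each other. We extend $E$ to $C$ as a subbundle of $\cV^{>-1}$, so that $E^*$ is a quotient of $\cV^{\ge0}$.

Let $t$ be a coordinate at a puncture. After adjoining a root of $t$ the monodromy is unipotent, and $E$ extends to a subbundle $\tilde E$ of the canonical extension. The formation of $\tilde E$ commutes with further base change. Choose a basis $\tilde v_1,\dots,\tilde v_g$ of $\tilde E$ consisting of eigenvectors for the Galois group. Then $E$ has the basis
$$v_i=t^{-\alpha_i}\tilde v_i,\qquad 0\le\alpha_i<1 .$$

\begin{defn}
The \emph{conductor} at the puncture is $c=\alpha_1+\dots+\alpha_g$. An index $i$ is \emph{regular} if $\alpha_i=0$ and the residue of $\nabla$ kills $\tilde v_i(0)$. Otherwise it is \emph{singular}. We always choose the basis so that the $\tilde v_i(0)$ with $i$ regular span the space of invariant vectors in $\tilde E(0)$ killed by the residue.
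\end{defn}

The conductor vanishes exactly when the local monodromy is unipotent. We need four standard results.

\begin{thm}[Schmid, \cite{Sch}]\label{schmid}
The Hodge norm of each $\tilde v_i$ grows at most logarithmically. If $i$ is regular, it is bounded.
\end{thm}

\begin{thm}[Faltings--Chai, Edixhoven, \cite{FC,Ed}]\label{neron}
The bundle $E^*$ is the Lie algebra of the N\'eron model of $A$. If $\mathcal A^0$ denotes the sheaf of holomorphic sections of its identity component, the exponential map gives an exact sequence
$$0\to\bar\Lambda\to E^*\to\mathcal A^0\to0 .$$
\end{thm}

\begin{thm}[Griffiths, Fujita; see \cite{Pe,Sch}]\label{pos}
\leavevmode
\begin{enumerate}
\item[\rm (1)] The bundle $E$ is nef. Its degree is at least the sum of the conductors, with equality only if $A$ is isotrivial.
\item[\rm (2)] A bounded holomorphic section of $E^{\otimes n}$ over $C^\circ$ that is killed by $\theta$ is flat.
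\end{enumerate}
\end{thm}

\begin{thm}[Deligne, Zucker, \cite{De,Zu}]\label{zucker}
\leavevmode
\begin{enumerate}
\item[\rm (1)] The following are equivalent: $H^0(C,E^*)=0$; $H^0(C^\circ,\VV)=0$; $A$ has no nonzero constant abelian subvariety.
\item[\rm (2)] The space $H=H^1(C,\bar\Lambda)\otimes\CC$ carries a Hodge structure of weight two, compatible with pull-back and trace. One has $H^{2,0}=H^0(C,K_C\otimes E)$, and the kernel of $H\to H^1(C,E^*)$ is $F^1H=H^{2,0}\oplus H^{1,1}$.
\end{enumerate}
\end{thm}

To write down classes in $F^1H$ we use one more bundle. Put $\cH=\cV^{\ge0}+E$. At a puncture,
$$\nabla\cV^{\ge0}=\{\,h\,dt/t\ :\ h\in\cV^{\ge0},\ h(0)\in\operatorname{im}(\operatorname{Res}\nabla)\,\}.$$
This is an $\cO_C$-module containing $K_C\otimes\cV^{>-1}$, and hence $K_C\otimes E$. By the Leibniz rule, $\nabla\cH$ is also a coherent $\cO_C$-module. Define the vector bundle $G$ by letting $K_C\otimes G$ be the image of $\nabla\cH$ in the meromorphic sections of $K_C\otimes E^*$. Then $E^*\subset G$ and $G^*\subset E$, with equality over $C^\circ$.

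\begin{lem}\label{G}
One has $\theta(G^*)\subset K_C\otimes E^*$. If $\sum\phi_iv_i$ is a section of $G^*$ near a puncture, then $t$ divides $\phi_i$ for every singular index $i$. In particular, sections of $G^*$ are bounded.
\end{lem}

\begin{proof}
By construction $\theta(E)\subset K_C\otimes G$, and the first assertion follows because $\theta$ is symmetric. A section of $G^*$ pairs holomorphically with $\cV^{>-1}$, so it lies in $\cV^{\ge0}$. Thus $t$ divides $\phi_i$ when $\alpha_i>0$. Its value in $\tilde E(0)$ is invariant and orthogonal to the image of the residue. The residue is skew-adjoint, so it kills this value. This gives the remaining divisibilities. Boundedness follows from Theorem \ref{schmid}.
\end{proof}

Finally, the base of our fibration will be given an orbifold structure.

\begin{thm}[see Behrend--Noohi, \cite{BN}]\label{orb}
A compact orbifold curve $\cB$ with trivial generic stabilizer and $\deg K_\cB\le0$ has a finite \'etale cover that is either an elliptic curve or a weighted projective line $\PP(a,b)$ with $\gcd(a,b)=1$.
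\end{thm}

Here $\PP(a,b)$ is the quotient stack of $\CC^2\setminus\{0\}$ by $\CC^*$, acting on the coordinates $x,y$ with weights $a,b$. Its canonical bundle is $\cO(-a-b)$. Every vector bundle on it is a sum of line bundles $\cO(d)$, because graded reflexive $\CC[x,y]$-modules are free.

\section{Proof of the Main Theorem}

We recall the statement to be proved.

\begin{thm}
Let $X$ be a smooth projective variety over a field $k$ of characteristic zero. Assume that $X_{\bar k}$ admits an abelian fibration $f:X_{\bar k}\to B$ over a curve and that $\kappa(X)\le0$. Then over some finite extension $k'/k$, either $X$ is dominated by an abelian variety, or the images of the nonconstant $k'$-morphisms $\PP^1\to X$ are Zariski dense. In both cases rational points on $X$ are potentially dense.
\end{thm}

\noindent\emph{Proof.}
The last assertion follows from the first and Theorem \ref{fj}. We may assume that $k$ is finitely generated, and we fix an embedding $\bar k\subset\CC$. Let $S\subset B(\bar k)$ be a nonempty finite set outside of which $A$ is an abelian scheme, $X$ is a torsor under it, and $\nu$ is defined.

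Fix a point of $S$ with local coordinate $t$. Let $J$ be the set of integers $j\ge1$ such that $f$ has a holomorphic section over a small disc $s^j=t$. Let $c(j)$ be the conductor of $A$ on this disc, and put
$$\mu(j)=\frac{1-c(j)}{j}.$$
The set $J$ contains the multiplicity of every component of the fiber and is closed under taking multiples. So it contains some $j$ with $c(j)=0$. Since $\mu(j)\le1/j$, the function $\mu$ attains a positive maximum on $J$, say at $j_0$. Let $\cB$ be the orbifold obtained by giving each point of $S$ its index $j_0$. The bundles $E$ and $G$, formed on the orbifold charts, are bundles on $\cB$. By construction:
\begin{equation}\label{local}
\text{on every small chart of $\cB$, the fibration has a section and $c<1$.}
\end{equation}

We now compare canonical bundles. What we need is the following form of the canonical bundle formula (compare \cite{FM}):
\begin{equation}\label{deg}
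\deg K_\cB+\deg E\le0 .
\end{equation}
On the disc $s^j=t$, let $\Omega_j$ be the wedge product of $ds$ with all the basis vectors $v_i$. Up to a unit,
$$\Omega_j=t^{\mu(j)}\,\frac{dt}{t}\wedge\tilde v,$$
where $\tilde v$ is a generator of $\det\tilde E$ that does not depend on $j$. Let $D$ be a component of multiplicity $j$ of the fiber. Near a general point of $D$, the function $s=t^{1/j}$ is part of a coordinate system on $X$. Each $2$-form $ds\wedge v_i$ is square integrable there, by Theorem \ref{schmid} and the inequality $\alpha_i<1$. Hence $v_i$ extends across $D$ as a relative $1$-form, and $\Omega_j$ is holomorphic along $D$. Since $\mu(j_0)\ge\mu(j)$, the form $\Omega_{j_0}$ is bounded near the general point of $D$. Therefore every section of $(K_\cB\otimes\det E)^{\otimes n}$ defines a holomorphic $n$-canonical form on $X$. As $\kappa(X)\le0$, this proves (\ref{deg}).

Since $\deg E\ge0$, Theorem \ref{orb} applies. Properties (\ref{local}) and (\ref{deg}) pass to finite \'etale covers of $\cB$, and these covers are defined over $\bar k$. From now on we use only these two properties. So we may replace $\cB$ by such a cover, $B$ by its coarse curve, and $X$ and $S$ by their pull-backs. There are two cases.

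\medskip
\noindent{\bf Case 1:} $\cB$ is an elliptic curve.
\medskip

Here $\deg E=0$. By Theorem \ref{pos}, $A$ is isotrivial and all conductors vanish. The local monodromies are finite and unipotent, hence trivial. After a further \'etale cover, $A$ is a constant abelian variety $A_0$. If $\tau$ is a local section of $f$, then $\nu(\tau)$ is a holomorphic map from a disc to $A_0$, and so it is divisible by $N$. It follows that $\nu^{-1}(0)$ extends to an unramified cover of $\cB$. A component $B'$ of this cover is an elliptic curve over which the torsor is trivial. Thus $A_0\times B'$ dominates $X$.

\medskip
\noindent{\bf Case 2:} $\cB=\PP(a,b)$.
\medskip

Let $A_0\subset A$ be the largest constant abelian subvariety and let $A'=A/A_0$. From now on $\VV$, $E$, $G$ and $g$ refer to $A'$, while $\Lambda$ remains the period lattice of $A$. Since $A$ is isogenous to $A_0\times A'$, both (\ref{local}) and (\ref{deg}) still hold. By Theorems \ref{pos} and \ref{zucker}, $E$ is nef and $E^*$ has no sections. Hence
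\begin{equation}\label{split}
E=\bigoplus_{i=1}^g\cO(d_i),\qquad d_i\ge1,\qquad d_1+\dots+d_g\le a+b .
\end{equation}

Let $C=\PP^1$, with affine coordinate $z$. A pair of binary forms of degrees $ae$ and $be$ without common zeros defines a map $\pi:C\to\cB$ with $\pi^*\cO(1)=\cO(e)$. We call $e$ its \emph{height} and write the forms as polynomials $x(z),y(z)$. The ramification divisor $R$ is the zero locus of
$$W=axy'-byx',\qquad \deg R=(a+b)e-2 .$$
We call $\pi$ \emph{admissible} if $R$ is reduced and $\pi$ is \'etale over $S$. A general $\pi$ of height $e\ge2$ is admissible. For such $\pi$, the bundles $E_C=\pi^*E$ and $G_C=\pi^*G$ are those attached to the pull-back of $A'$ in Section 2, and $c<1$ at every puncture. We call a form $\omega\in H^0(C,K_C\otimes E_C)$ \emph{old} if it is pulled back from $H^0(\cB,K_\cB\otimes E)$. Old forms vanish on $R$. By (\ref{split}) they form a space of dimension at most one, which is zero if $g\ge2$.

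Since $E_C$ is ample, $\VV$ has no flat sections over $C^\circ$. By Lemma \ref{G}, a global section of $G_C^*$ is bounded, and $\theta$ maps it to $H^0(K_C\otimes E_C^*)=0$. So it is flat, and therefore zero. This shows that
$$G=\bigoplus_{i=1}^g\cO(n_i),\qquad n_i\ge1 .$$

We proceed through four claims. In the first three we assume $g\ge1$. The first is where the inequality $c<1$ is needed. We write $\iota_\lambda$ for contraction with $\lambda\in E^*$.

\begin{claim}\label{c1}
Let $\pi$ be admissible, $r\ge1$ and $q\ge0$. Let $\Phi$ be a global section of $\Sym^qG_C^*\otimes\bigwedge^rE_C$, viewed over $C^\circ$ as a polynomial map $E_C^*\to\bigwedge^rE_C$. If $\iota_\lambda\Phi(\lambda)=0$ for all $\lambda$, then $\Phi=0$.
\end{claim}

This is clear for $q=0$, so let $q\ge1$. Applying $\theta$ to the symmetric factor gives a section of
$$\pi^*\big(\Sym^{q-1}G^*\otimes E^*\otimes K_\cB\otimes\textstyle\bigwedge^rE\big).$$
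By (\ref{split}) this bundle is a sum of negative line bundles, so the section is zero. Thus $\Phi(\lambda+\lambda_1)=\Phi(\lambda)$ for all $\lambda_1$ in $\operatorname{im}\theta=(\ker\theta)^\perp$. The hypothesis then gives $\iota_{\lambda_1}\Phi(\lambda)=0$ as well. Hence $\Phi$, as a section of $E_C^{\otimes(q+r)}$, is killed by $\theta$.

Near a puncture write
$$\Phi=\sum\phi_{\mathbf q,I}(t)\,\lambda_1^{q_1}\cdots\lambda_g^{q_g}\,v_I,$$
where now $\lambda_i=\langle v_i,\lambda\rangle$ and $v_I=\bigwedge_{i\in I}v_i$. We show that each term involving a singular index tends to zero in norm. For such a term put
$$u=\sum_{i\text{ singular}}q_i,\qquad \beta=\sum_iq_i\alpha_i+\sum_{i\in I}\alpha_i .$$
By Theorem \ref{schmid} it suffices to prove that $\operatorname{ord}\phi_{\mathbf q,I}>\beta$. By Lemma \ref{G}, $\operatorname{ord}\phi_{\mathbf q,I}\ge u$. Let $Q$ be the set of singular indices $i$ with $q_i>0$.
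\begin{itemize}
\item Suppose some $i\in Q$ is not in $I$. Then $\alpha_i+\sum_{j\in I}\alpha_j\le c$, so $\beta\le(u-1)+c<u$.
\item Suppose $Q$ contains two distinct indices $i,j$. Then $\alpha_i+\alpha_j\le c$, so $\beta\le(u-2)+2c<u$.
\item Otherwise there is a singular index $i\in I$ with $Q\subset\{i\}$. The coefficient of $\lambda^{\mathbf q}\lambda_i\,v_{I\setminus\{i\}}$ in $\iota_\lambda\Phi(\lambda)$ is zero. This expresses $\phi_{\mathbf q,I}$ as a signed sum of coefficients of monomials $\lambda^{\mathbf q}\lambda_i/\lambda_j$ with $j$ regular. Each of these coefficients is divisible by $t^{u+1}$, while $\beta\le u+c<u+1$.
\end{itemize}
The terms involving only regular indices are bounded. So $\Phi$ is bounded, and it is flat by Theorem \ref{pos}.

Let $\mathbb U\subset\VV$ be the smallest local subsystem over $C^\circ$ with $\Phi\in\mathbb U^{\otimes(q+r)}$. It lies in $E_C$, so its Hodge metric is flat. Suppose that the monodromy at some puncture has an eigenvector $w\in\mathbb U$ with eigenvalue different from $1$. By minimality of $\mathbb U$, contracting $\Phi$ with $\bar w$ in a suitable factor gives a tensor of constant nonzero norm. On the other hand, for regular $i$ the function $\langle v_i,\bar w\rangle$ is bounded and has the form $t^\delta h(t)$, with $h$ single-valued and $\delta\in\mathbb R\setminus\mathbb Z$. So it tends to zero. Then the contraction tends to zero too, a contradiction. Thus $\mathbb U$ has trivial local monodromies and is constant on $\PP^1$. Since $\VV$ has no flat sections, $\mathbb U=0$. This proves Claim \ref{c1}.

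\begin{claim}\label{c2}
Let $e>(2g^2+4)(a+b+1)$ and let $\pi$ be general of height $e$. Then there is $\lambda\in H^0(C,K_C\otimes G_C)$ with the following property: every $\omega\in H^0(C,K_C\otimes E_C)$ such that $\langle\omega,\lambda\rangle(p)=0$ for all $p\in R$ is old.
\end{claim}

\noindent{\bf Case 2.1:} $g=1$.
\medskip

Choose $\lambda$ with no zeros on $R$. Then $\omega$ vanishes on $R$, so it is a section of $\pi^*(K_\cB\otimes E)$. By (\ref{split}), $K_\cB\otimes E$ is negative or trivial. Hence $\omega$ is old.

\medskip
\noindent{\bf Case 2.2:} $g\ge2$.
\medskip

For $0\le m\le2g^2$, let $U_m$ be the vector space of tuples of polynomials $\xi=(x,y,\ell_1,\dots,\ell_g)$ with
$$\deg x\le ae,\qquad\deg y\le be,\qquad\deg\ell_i\le n_ie-2-m .$$
A general $\xi$ defines an admissible $\pi$ with $\infty\notin R$, and a section $\lambda$ of $K_C\otimes G_C(-m)$ with no zeros on $R$. In the coordinates on $E^*$ given by (\ref{split}) we have $\lambda=M(x,y)\ell$. Here $M$ is a fixed matrix of weighted homogeneous rational functions, regular and invertible away from $S$.

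The variety of pairs $(\xi,p)\in U_m\times\CC$ with $W(p)=0$ is an affine bundle over the product of $\CC$ with the quadric $axy'=byx'$. So it is irreducible. Consequently:
\begin{equation}\label{uniform}
\begin{gathered}
\text{for general $\xi$, a constructible condition on $(\xi,p)$}\\
\text{holds at all points $p\in R$ or at none.}
\end{gathered}
\end{equation}
Let $h(m)$ be the dimension, for general $\xi\in U_m$, of the space of forms $\omega$ with $\langle\omega,\lambda\rangle=0$ on $R$. We must prove that $h(0)=0$. This follows from the two inequalities
\begin{equation}\label{two}
h(m)\le\max\{h(m+1)-1,\,0\},\qquad h(2g^2)\le2g^2 .
\end{equation}

For the first, take a general $(x,y,\ell)\in U_{m+1}$. If $h(m+1)=0$, multiply $\ell$ by a linear polynomial with no zero on $R$ and use semicontinuity. Suppose that $h(m+1)>0$. We have
$$h^0(K_C\otimes E_C)=e\sum d_i-g\le\deg R,$$
so the conditions imposed by the points of $R$ are linearly dependent. By (\ref{uniform}), each one of them is implied by the others. Let $\omega\ne0$ be a solution. It has at most $e\max d_i-2<\deg R$ zeros, so $\omega(p)\neq0$ for some $p\in R$. Choose $(x,y,\hat\ell)\in U_m$ with $\langle\omega,M\hat\ell\rangle(p)\ne0$. Consider the conditions defined by $(z-p)\ell+\epsilon\hat\ell$, and divide the condition at $p$ by $\epsilon$. At $\epsilon=0$ the solution space has dimension $h(m+1)-1$. Semicontinuity gives the first inequality.

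For the second, put $m=2g^2$ and suppose that $h(m)>2g^2$. We will construct a tensor forbidden by Claim \ref{c1}. For general $\xi$, let
$$\cN=\ker\big(\lambda:E_C\to\cO_R\big)\cong\bigoplus_{i=1}^g\cO(k_i),\qquad k_1\ge\dots\ge k_g .$$
Then $h(m)=h^0(\cN(-2))$, so $k_1\ge2g+2$. By (\ref{split}), $\deg\cN\le2$, so $k_g\le1$. Hence there is a least $r$ with $k_r-k_{r+1}\ge3$, and $k_r\ge k_1-2(g-2)>2$. The subsheaf $\cF=\bigoplus_{i\le r}\cO(k_i)$ is a term of the Harder--Narasimhan filtration of $\cN$. So it varies algebraically with general $\xi$.

If the saturation of $\cF$ in $E_C$ were orthogonal to $\lambda$ at no point of $R$, we would have $\deg\cF\le\deg E_C-\deg R\le2$, which is false. By (\ref{uniform}) the saturation is orthogonal to $\lambda$ at every point of $R$, so it lies in $\cN$. Thus $\cF$ is a subbundle of $E_C$ and
\begin{equation}\label{perp}
\cF_p\subset\lambda(p)^\perp\qquad\text{for all }p\in R .
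\end{equation}

We show next that the fiber $\cF_{z_0}\subset\CC^g$ depends only on $\xi(z_0)$ and $\xi'(z_0)$. Let $\eta$ be a tuple with $z^2\eta\in U_m$, and put
$$\delta(z_0)=\frac{d}{d\epsilon}\Big|_{\epsilon=0}\,\cF\big(\xi+\epsilon(z-z_0)^2\eta\big)_{z_0}.$$
The variation is quadratic in $z_0$, so $\delta$ is a global section of $\mathcal Hom(\cF,E_C/\cF)(2)$. If $z_0\in R$, the variation keeps $z_0$ in $R$ and does not change $\lambda(z_0)$. By (\ref{perp}), $\delta(z_0)$ then takes values in $\lambda(z_0)^\perp/\cF_{z_0}$. Therefore $\delta$ is a section of $\mathcal Hom(\cF,\cN/\cF)(2)$. This bundle is a sum of negative line bundles by the choice of $r$, so $\delta=0$.

The construction commutes with translations in $z$. So there is a polynomial map
$$\Psi=(\Psi_I)_{|I|=r}:\CC^{2g+4}\to\textstyle\bigwedge^r\CC^g,$$
whose components have no common factor, such that $\Psi(\xi(z),\xi'(z))$ is a Pl\"ucker vector of $\cF_z$. Give the variables $x,x'$ weight $a$, the variables $y,y'$ weight $b$, and $\ell_i,\ell_i'$ weight $n_i$. The construction of $\cF$ is equivariant for this scaling, with weights $d_i$ on $\CC^g$, and is invariant under scaling $\ell$. Put $d_I=\sum_{i\in I}d_i$. Then there are integers $D$ and $n$ such that every nonzero $\Psi_I$ has weight $w_I=d_I-D$ and is homogeneous of degree $n$ in $(\ell,\ell')$.

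We show that $D\ge0$. Fix $I$ with $\Psi_I\ne0$. The common zeros of the components of $\Psi$ have codimension at least two, so for general $\xi$ the curve $(\xi(z),\xi'(z))$, $z\in\CC$, avoids them. Hence $\Psi_I(\xi(z),\xi'(z))$ is a component of the map $\det\cF\to\bigwedge^rE_C$, and its degree in $z$ is at most $ed_I$.

For a lower bound put $\zeta=1/z$. An entry of $\xi$ of degree $d$ is $z^d\tilde\xi(\zeta)$, and its derivative is $z^d(d\zeta\tilde\xi-\zeta^2\tilde\xi')$. By homogeneity,
$$\Psi_I(\xi(z),\xi'(z))=z^{ew_I-(m+2)n}\,T\big(\zeta,\tilde\xi(\zeta),\tilde\xi'(\zeta)\big)$$
for a nonzero polynomial $T$ independent of $\xi$. All weights are positive, so $\Psi_I$ has total degree at most $w_I$. Thus $n\le w_I$, and $T$ has degree at most $2w_I$ in its first variable. Since $(\tilde\xi(0),\tilde\xi'(0))$ is general, the last factor vanishes at $\zeta=0$ to order at most $2w_I$. We obtain
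$$(e-m-4)\,w_I\le e\,d_I .$$
As $d_I\le a+b$ and $e>(m+4)(a+b+1)$, this forces $w_I\le d_I$, that is, $D\ge0$.

By (\ref{perp}), $\iota_{M\ell}\Psi=0$ on the irreducible hypersurface $axy'=byx'$, and $\Psi$ does not vanish identically there. Parametrize this hypersurface by $x'=\rho ax$, $y'=\rho by$, and expand $\Psi$ in monomials in $\rho$ and $\ell'$. Let $\Phi(x,y,\ell)$ be a nonzero coefficient. It satisfies $\iota_{M\ell}\Phi=0$ and is homogeneous of some degree $q$ in $\ell$. Its components have weights $d_I-D'$ for some $D'\ge D\ge0$. So $\Phi$ is a nonzero section of $\Sym^qG^*\otimes\bigwedge^rE\otimes\cO(-D')$ on $\cB$. Pull it back to $C$ and multiply by a nonzero section of $\cO(eD')$. The result contradicts Claim \ref{c1}. This proves (\ref{two}), and with it Claim \ref{c2}.

\medskip

We now translate Claim \ref{c2} into Hodge theory. For admissible $\pi$ put $H=H^1(C,\bar\Lambda)\otimes\CC$. Since $C=\PP^1$, the constant part $A_0$ does not contribute to $H$. Let $H_0\subset H$ be the kernel of the trace map to $B$.

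Represent $\gamma\in F^1H$ by a \v Cech cocycle of flat sections. By Theorem \ref{zucker}, its image in $E_C^*$ is the coboundary of a unique collection $\sigma$ of local holomorphic sections. Near $p\in R$, both $E_C^*$ and the flat sections are pulled back from the base, and $d\pi(p)=0$. So the derivative
$$d\sigma(p)\in(K_C\otimes E_C^*)_p$$
is well defined, and it depends linearly on $\gamma$. We call $\gamma$ \emph{salient} if every $\omega\in H^0(K_C\otimes E_C)$ with $\langle\omega,d\sigma\rangle(p)=0$ for all $p\in R$ is old. This is a condition of maximal rank, so it is Zariski open.

\begin{claim}\label{c3}
Let $\pi$ be as in Claim \ref{c2}. There is a nonempty open cone in $H_{0,\mathbb R}$ each of whose elements becomes a salient class of type $(1,1)$ on some small admissible deformation of $\pi$.
\end{claim}

Take $\lambda$ as in Claim \ref{c2}. The kernel of $\nabla\cH\to K_C\otimes G_C$ contains $K_C\otimes E_C$ with a quotient of finite length. Since $E_C$ is ample, this kernel has no $H^1$, and $\lambda$ lifts to a global section of $\nabla\cH$. Its local primitives in $\cH$ differ by flat sections, so they define a class $\gamma\in H$. Their images under $\cH\to E_C^*$ show that $\gamma\in F^1H$ and that $d\sigma(p)=\lambda(p)$. So $\gamma$ is salient.

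The same computation gives $d\sigma(p)=0$ for classes in $H^{2,0}$. This also holds for $(1,1)$-classes pulled back from $B$, since then $\sigma$ is a pull-back. Hence $H_0^{1,1}$ contains a salient class. Its real points are Zariski dense, so we may choose $\gamma\in H_0^{1,1}$ real and salient.

Now we move the branch points. Near each $p\in R$ choose coordinates in which $\pi$ is $t=s^2$. For small $\epsilon=(\epsilon_p)\in\CC^R$, replace a disc around $p$ by the disc $t=s_\epsilon^2+\epsilon_p$. This gives an admissible cover $C_\epsilon\cong\PP^1$ of height $e$, and the spaces $H_0\subset H$ are constant in this family. Choose forms $\omega_i(\epsilon)$, holomorphic in $\epsilon$, that give a basis of $H^{2,0}(C_\epsilon)$ modulo old forms. For $\gamma'\in H_{0,\mathbb R}$ put
$$\psi_i(\epsilon,\gamma')=\int\omega_i(\epsilon)\cup\gamma'.$$
Old forms are orthogonal to $H_0$, so $\gamma'$ has type $(1,1)$ on $C_\epsilon$ exactly when $\psi(\epsilon,\gamma')=0$.

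The image of $\gamma$ in $H^1(C_\epsilon,E^*_{C_\epsilon})$ is represented by the sections $\sigma$ on the annuli along which the new discs were glued. So $\psi_i(\epsilon,\gamma)=\pm\sum_p\oint\langle\omega_i(\epsilon),\sigma\rangle$. Near $p$ write $\sigma=\sigma^+(t)+s\,\sigma^-(t)$. Both $\sigma^\pm$ are holomorphic on the new disc, and on the annulus
$$s=s_\epsilon+\frac{\epsilon_p}{2s_\epsilon}+O(\epsilon_p^2).$$
By the residue theorem, in these coordinates,
$$\frac{\partial\psi_i}{\partial\epsilon_p}(0,\gamma)=\mathrm{const}\cdot\langle\omega_i(0),d\sigma\rangle(p),$$
with a nonzero constant. Thus salience is equivalent to the surjectivity of $\partial\psi/\partial\epsilon$. By the implicit function theorem, for each $\gamma'\in H_{0,\mathbb R}$ near $\gamma$ there is a small $\epsilon$ at which $\psi(\epsilon,\gamma')=0$ and $\partial\psi/\partial\epsilon$ is still surjective. Both properties are preserved by scaling $\gamma'$. This proves Claim \ref{c3}.

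\medskip

It remains to deal with the torsor. Let $\pi:C\to\cB$ be \'etale over $S$. An \emph{approximate section} of $X$, or of $A$, is a $C^\infty$ section of the pulled-back family over $C^\circ$ that is meromorphic near every puncture.

Let $P$ be an approximate section of $A$ that meets the identity component of the N\'eron model at each puncture. By Theorem \ref{neron} it has local logarithms, and their differences define a class $\cl(P)\in H^1(C,\bar\Lambda)$. Every class arises in this way, as one sees with a partition of unity that is constant near the punctures. If $\tau$ is an approximate section of $X$, then $n\nu(\tau)$ meets the identity components for some $n\ge1$. We put
$$\cl(\tau)=\frac{\cl(n\nu(\tau))}{nN}\in H_{\mathbb Q},\qquad\text{so that}\qquad\cl(\tau+P)=\cl(\tau)+\cl(P).$$

Approximate sections persist under small deformations of $\pi$. Indeed, since $\pi$ is \'etale over $S$, the source curves can be identified by diffeomorphisms that commute with the projections near the punctures. We then lift the resulting homotopy to the torus bundle, keeping it constant near the punctures. The class $\cl(\tau)$ is rational and varies continuously, so it is constant.

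\begin{claim}\label{c4}
There are covers $\pi:\PP^1\to\cB$ of arbitrarily large height, \'etale over $S$, on which $X$ has an approximate section $\tau$ with $\cl(\tau)\in H_0$.
\end{claim}

Start with an admissible cover $C_1\to\cB$. By (\ref{local}) we can choose sections of $X$ near its punctures. The obstruction to extending them to an approximate section is a class $o\in H^2_c(C_1^\circ,\Lambda)$. For suitable $n$, the map $n\nu$ sends these local sections to exponentials, which are homotopic to zero. Hence $nN\cdot o=0$.

Let $\varphi:C_2\to C_1$ be a cyclic cover of degree $nN$, totally ramified over two points of $C_1^\circ$ and unramified elsewhere. Then $C_2\cong\PP^1$, and $\pi_1(C_2^\circ)\to\pi_1(C_1^\circ)$ is surjective. By Poincar\'e duality $H^2_c(C_i^\circ,\Lambda)$ is the group of coinvariants of $\Lambda$, so $\varphi_*$ is an isomorphism on $H^2_c$. Since $\varphi_*\varphi^*o=nN\cdot o=0$, there is an approximate section $\tau_2$ on $C_2$.

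Let $\chi:C\to C_2$ be another cover of this kind, of any degree $d$ such that $d\cl(\tau_2)$ is integral. Surjectivity on fundamental groups implies that $\chi_*$ is surjective on $H_1(\,\cdot\,,\Lambda)=H^1_c(\,\cdot\,,\Lambda)$. So it is surjective on the quotient $H^1(\,\cdot\,,\bar\Lambda)$. Choose an approximate section $P$ of $A$ on $C$ with $\chi_*\cl(P)=d\cl(\tau_2)$. Then the class of $\tau=\chi^*\tau_2-P$ has trace zero. This proves Claim \ref{c4}.

\medskip

We can now finish Case 2. Take $\pi$ and $\tau$ as in Claim \ref{c4}, of large height. If $g\ge1$, a small deformation makes $\pi$ general in the sense of Claim \ref{c2}. The classes $\cl(\tau+P)$ lying in $H_0$ form a translate of a full lattice in $H_{0,\mathbb R}$, so one of them lies in the open cone of Claim \ref{c3}. After changing $\tau$ and deforming $\pi$ once more, we may therefore assume that $\cl(\tau)$ has type $(1,1)$ and is salient. If $g=0$, then $H=0$ and there is nothing to arrange.

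Since $\cl(\tau)$ has type $(1,1)$ and $H^1(C,\cO_C)=0$, the cocycle of $n\nu(\tau)$ is a holomorphic coboundary in the Lie algebra bundle of the N\'eron model of $A$. So this bundle has a global $C^\infty$ section $v$, holomorphic near the punctures, such that $n\nu(\tau)-\exp(nNv)$ is holomorphic. Replace $\tau$ by $\tau-\exp(v)$, which has the same class. Now $n\nu(\tau)$ is holomorphic, and so is $\tau$, because $n\nu$ is \'etale. It is meromorphic at the punctures. Hence $\tau$ is an algebraic morphism $C\to X$ over $B$.

Let $P'$ be the image of $n\nu(\tau)$ in $A'$. At $p\in R$ the differential of $P'$ is vertical and equals $nN\,d\sigma(p)$. Thus salience, like admissibility, is a Zariski open condition in algebraic families of pairs $(\pi,\tau)$. Our pair is defined over a finitely generated $\bar k$-algebra. Specializing at a general $\bar k$-point, we may assume that it is defined over $\bar k$.

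The multiples of $P'$ are Zariski dense in $A'$ over $\bar k(C)$. Otherwise $P'$ maps to zero in some nonzero quotient $A''$ of $A'$ over $\bar k(C)$. The Hodge bundle $E''$ of $A''$ is a direct summand of $E_C$, and it is orthogonal to $d\sigma(p)$ for every $p\in R$. By salience, all sections of $K_C\otimes E''$ are old. But $h^0(K_C\otimes E'')\ge e-1\ge2$, a contradiction.

By Theorem \ref{fj}, $A_0(\bar k)$ has a finitely generated dense subgroup. Together with $\nu(\tau)$ it generates a finitely generated subgroup $\Gamma\subset A(\bar k(C))$ that is Zariski dense in $A$. Choose a finite extension $k'/k$ over which the fibration, the covers, $\tau$ and the generators of $\Gamma$ are all defined. The translates $\tau+P$ with $P\in\Gamma$ are nonconstant $k'$-morphisms $\PP^1\to X$, and their images are Zariski dense. This settles Case 2 and proves the theorem.
\hfill$\Box$

\end{document}
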